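\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Cov}{Cov}

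\title{Uniqueness of the infinite volume limit and mass gap\\ for the $P(\Phi)_2$ model at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Summary}
The $P(\Phi)_2$ measures on spheres of radius $R\to\infty$ are known to have accumulation points on the plane which obey the Osterwalder--Schrader axioms, clustering possibly excepted. We prove that for every polynomial, every coupling constant and all but countably many values of the external field, the entire sequence converges and its limit obeys all the axioms. If the susceptibility is finite, which is the case outside a closed set of external fields of Lebesgue measure zero, then the limit has a mass gap, and the convergence holds locally in total variation at the rate $R^{-2}(\log R)^4$. No small parameter, symmetry or Lee--Yang property is assumed.

\section{Introduction and the main result}

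A Euclidean field determines a relativistic field with a unique vacuum once it obeys the Osterwalder--Schrader axioms~\cite{OS}: regularity (OS0), Euclidean invariance (OS1), reflection positivity (OS2), symmetry (OS3) and clustering (OS4). We use them in the form given in~\cite[Ch.~1]{J}. The theory has a mass gap if the vacuum energy is isolated in the spectrum of the Hamiltonian. For the $P(\Phi)_2$ model the first four axioms can be obtained by compactness. Clustering and the mass gap concern large distances and may fail at a phase transition. Our aim is to show that they fail only for exceptional parameters.

\subsection*{Review of the literature}
The following results are the closest to ours.
\begin{itemize}
\item[$\blacksquare$] Duch, Dybalski and Jahandideh~\cite{DDJ} constructed the model, for any polynomial and coupling, as a subsequential limit of measures on spheres. The thesis~\cite{J} gives a detailed account. Uniqueness of the limit and decay of correlations are left open in both.

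\item[$\blacksquare$] Fr\"ohlich and Simon~\cite{FS} constructed clustering states for every polynomial by a different limiting procedure, and related their uniqueness to differentiability of the pressure in the external field. For the Ising model this criterion is due to Lebowitz and Martin-L\"of~\cite{LML}. It provides no rate of decay.

\item[$\blacksquare$] Cluster expansions give a mass gap at weak coupling~\cite{GJS}, in a strong external field~\cite{Sp} and at low temperature~\cite{Im}. Uniqueness of suitably regular Gibbs measures at weak coupling was shown in~\cite{AHZ}.

\item[$\blacksquare$] For even quartic polynomials in a non-zero external field, Guerra, Rosen and Simon~\cite{GRS3} obtained a mass gap from the Lee--Yang theorem, which is not available for general polynomials.

\item[$\blacksquare$] Bauerschmidt, Dagallier and Weber~\cite{BDW} proved uniqueness of the invariant measure of the $\Phi^4_2$ dynamics above the critical temperature. Stochastic quantization also yields a mass gap at small coupling, for $\Phi^4_3$~\cite{DHYZ} and for standard and fractional $\Phi^4_2$~\cite{DG}.

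\item[$\blacksquare$] On a fixed lattice, for even potentials in zero field, exponential decay throughout the high temperature phase was proved by Panagiotis and Veitch~\cite{PV} and, for a smaller class, by van Engelenburg, Heeney and Lis~\cite{EHL}.
\end{itemize}
To our knowledge, for a general polynomial no mass gap was known outside the perturbative regimes listed above.

\subsection*{$P(\Phi)_2$ model and the main result}
Let $n\geq4$ be even, $\lambda>0$, and let $P(\tau)=\sum_{j=0}^na_j\tau^j$ be a real polynomial with $a_n=1/n$. For an external field $h\in\bR$ put $P_h(\tau):=\lambda P(\tau)-h\tau$. On the sphere $\bS_R$, $R\in\bN_+$, with volume measure $\rho_R$, consider
\[
\mu_{R,h}(\rd\phi):=\frac1{\cZ_{R,h}}\exp\Big(-\int_{\bS_R}\wick{P_h(\phi)}\,\rd\rho_R\Big)\,\nu_R(\rd\phi).
\]
Here $\nu_R$ is the centered Gaussian measure with covariance $(1-\Delta_R)^{-1}$, and the Wick ordering refers to $\nu_R$. Let $\tilde\mu_{R,h}:=\jmath_R^*\sharp\mu_{R,h}$ be the corresponding measure on $\mathscr S'(\bR^2)$ in the stereographic coordinates $\jmath_R:\bR^2\to\bS_R$ of~\cite{J}. In these coordinates the metric is $w_R(x)\,\rd x^2$ with $w_R(x)=(1+|x|^2/4R^2)^{-2}$.

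\begin{thm}[\cite{DDJ,J}]\label{thm:known}
For every $h$ the sequence $(\tilde\mu_{R,h})_R$ is tight. Each accumulation point $\mu$ obeys OS0--OS3 and satisfies $\int\exp(\phi(f)^n)\,\rd\mu\leq2$ for all $f$ in a neighbourhood of zero in $\mathscr S(\bR^2)$.
\end{thm}

For every $h$ choose an accumulation point $\mu_h$. By translation invariance $\int\phi(f)\,\rd\mu_h=\fm(h)\int f$ for a number $\fm(h)$, the magnetization. We define the susceptibility by
\[
\chi(h):=\limsup_{\delta\downarrow0}\frac{\fm(h+\delta)-\fm(h-\delta)}{2\delta}.
\]
Let $\La_r:=[-r,r)^2$ and $\La_r(z):=z+\La_r$. For $\La\subset\bR^2$ let $\cF_\La$ be the $\sigma$-algebra generated by $\phi(f)$, $f\in C_c^\infty(\operatorname{int}\La)$, and let $\|\mu-\mu'\|_\La:=\sup_{E\in\cF_\La}|\mu(E)-\mu'(E)|$. We write $\nu$ for the Gaussian measure on the plane with covariance $(1-\Delta)^{-1}$. Wick ordering on the plane refers to $\nu$. A \emph{potential} is a function $Q(x,\tau)=\sum_{j=0}^nb_j(x)\tau^j$.

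\begin{dfn}\label{def:gibbs}
Let $Q$ have smooth coefficients and let $\La$ be a box. A probability measure $\mu$ is \emph{Gibbs in $\La$} for $Q$ if $\mu\ll\nu$ on $\cF_\La$ and
\[
\int F(\phi-f)\,\mu(\rd\phi)=\int F(\phi)\,e^{-S_f(\phi)}\,\mu(\rd\phi)
\]
for all $\cF_\La$-measurable $F\geq0$ and all $f\in C_c^\infty(\operatorname{int}\La)$, where
\[
S_f(\phi):=\phi((1-\Delta)f)+\tfrac12\langle f,(1-\Delta)f\rangle+\int\wick{Q(x,\phi+f)-Q(x,\phi)}\,\rd x .
\]
It is a \emph{Gibbs measure} if this holds for every box.
\end{dfn}

By the Cameron--Martin formula this covers the solutions of the DLR equations of~\cite{GRS}. No regularity condition at infinity is imposed.

\begin{thm}\label{thm:main}
Let $P$ and $\lambda$ be arbitrary as above. The function $\fm$ is non-decreasing. Its set of discontinuities $\cN_0$ is at most countable, and the set $\cN:=\{h:\chi(h)=\infty\}\supset\cN_0$ is closed and has Lebesgue measure zero. Neither set depends on the choice of the accumulation points.
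\begin{itemize}
\item[(A)] If $h\notin\cN_0$, then the entire sequence $(\tilde\mu_{R,h})_R$ converges to $\mu_h$, both weakly and in $\|\cdot\|_{\La_r}$ for every $r$. The limit is the only Gibbs measure for $P_h$ and obeys all the axioms OS0--OS4.
\item[(B)] If $h\notin\cN$, then there are $C,m\in(0,\infty)$, locally uniform in $h$, such that for all $r,s,R\in\bN_+$,
\begin{align}
\|\tilde\mu_{R,h}-\mu_h\|_{\La_r}&\leq C\,(r+\log R)^4R^{-2},\label{eq:rate}\\
|\Cov_{\mu_h}(F,G)|&\leq C\,r\,e^{-ms}\,\|F\|_\infty\|G\|_{L_1(\mu_h)},\label{eq:mixing}
\end{align}
whenever $F$ is $\cF_{\La_r}$-measurable and $G$ is $\cF_{\bR^2\setminus\La_{r+s}}$-measurable. The reconstructed Hamiltonian has spectrum in $\{0\}\cup[m,\infty)$, and the eigenvalue $0$ is simple.
\end{itemize}
\end{thm}

\begin{cor}\label{cor:quartic}
If $n=4$, then (A) and (B) hold for every $h\neq h_0:=\lambda P'(-a_3)-a_3$.
\end{cor}

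\begin{rem}
The principal new statement is (B). Item (A) is the counterpart of~\cite{FS} for the limit of spheres and for arbitrary Gibbs measures. The corollary extends the mass gap of~\cite{GRS3} by the bounds~\eqref{eq:rate} and~\eqref{eq:mixing}. Some exceptional set is unavoidable, since a deep quartic double well has two phases at $h=0$~\cite{GJS75}. We do not decide whether the sequence converges for $h\in\cN_0$, and we do not locate $\cN$ when $n\geq6$.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Thm.~\ref{thm:lattice} bounds the influence of boundary conditions on the lattice, uniformly in the lattice spacing. Props.~\ref{prop:transfer} and~\ref{prop:sphere} carry this bound over to the spheres. The claims about $\fm$, $\cN_0$, $\cN$, convergence and uniqueness are deduced in Sec.~\ref{sec:convergence}. Clustering, the bound~\eqref{eq:mixing} and the mass gap are proved in Sec.~\ref{sec:clustering}.
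\end{proof}

\subsection*{Plan of the paper}
Sec.~\ref{sec:prelim} introduces the lattice measures. In Sec.~\ref{sec:sq} we use the Da Prato--Debussche decomposition~\cite{DPD} and the energy method, as in~\cite{DDJ}, to prove a local bound which is independent of the boundary condition. Bounds of this kind for the $\Phi^4_3$ dynamics are due to Moinat and Weber~\cite{MW}.

Sec.~\ref{sec:perc} represents the difference of two copies of the field by a percolation model. This is Sheffield's cluster swapping~\cite{Sh}, which refines van den Berg's disagreement percolation~\cite{vdB}. We show that it has a finite energy property on the unit scale, uniformly in the lattice spacing.

In Sec.~\ref{sec:influence} we show that finite susceptibility forces the influence of a boundary at distance $L$ to be $O(1/L)$, and that this borderline decay implies exponential decay. The use of a surface tension in Prop.~\ref{prop:surface} is adapted from work on the random field Ising model~\cite{AP,AHP}. There the borderline is overcome by tortuosity~\cite{DX,AHP}. We use instead a finite energy argument, related in spirit to~\cite{MOS}, and a standard finite size criterion, cf.~\cite{MO}. Secs.~\ref{sec:infinite} and~\ref{sec:clustering} return to the continuum.

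\section{Preliminaries}\label{sec:prelim}

\subsection{Lattice measures}
Let $\eps=2^{-N}$ and $M:=1/\eps$. Until the end of Sec.~\ref{sec:influence}, a subset of the plane stands for its intersection with $\eps\bZ^2$. We write $\int_Df:=\eps^2\sum_{x\in D}f_x$, and $\nabla,\Delta$ are the lattice gradient and Laplacian. Norms of $\nabla f$ over $D$ involve the edges with both ends in $D$. The set of outer neighbours of $D$ is $\partial D$. A \emph{cell} is a set $B(z):=z+[0,1)^2$ with $z\in\bZ^2$.

Let $\nu_\eps$ be the Gaussian measure whose covariance $G_\eps(x-y)$ is the kernel of $(1-\Delta)^{-1}$. Recall that $0\leq G_\eps(x)\leq C\log(2+(|x|+\eps)^{-1})$. In particular, for fixed $r$,
\begin{equation}\label{eq:max}
\lim_{\eps\to0}\nu_\eps\big(\max\nolimits_{\La_r}|\phi|>M/2\big)=0.
\end{equation}
We set $Q(x,\tau,c):=e^{-c\partial_\tau^2/2}Q(x,\tau)$ and $\wick{Q(x,\phi)}:=Q(x,\phi_x,G_\eps(0))$.

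The coefficients $b_j$ of a potential need only be Lipschitz on each cell. We denote by $\|Q\|_D$ the largest of their suprema and Lipschitz constants over the cells in $D$. Fix a bound $h_*$ for all external fields below. A potential is \emph{admissible} if $b_n\geq\lambda/2n$ and $\|Q\|\leq\|P_0\|+h_*+\lambda$ on the domain considered. Constants $C,c>0$ depend only on $P,\lambda,h_*$ unless stated otherwise, and $\eps$ is small depending on the same data.

\begin{dfn}
For finite $D$ and $\eta\in[-M,M]^{\partial D}$, let $\gamma^\eta_{D,Q}$ be the probability measure on $[-M,M]^D$ with density proportional to
\[
\exp\Big(-\frac12\sum_{xy}(\phi_x-\phi_y)^2-\int_D\big(\tfrac12\phi^2+\wick{Q(\cdot,\phi)}\big)\Big),
\]
where the sum runs over the edges meeting $D$ and $\phi=\eta$ on $\partial D$. A \emph{state in $D$} for $Q$ is a measure whose marginal on $D\cup\partial D$ is a mixture of the measures $\gamma^\eta_{D,Q}$.
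\end{dfn}

A state in $D$ is a state in every subset of $D$. By the FKG and Holley inequalities~\cite{Pr}, increasing functions are positively correlated under $\gamma^\eta_{D,Q}$, and this measure increases stochastically with $\eta$ and with $-b_1$.

\subsection{Wick powers}
Put $\beta:=1-1/2n$ and $\cE_r(\psi):=1+\int_{\La_r}(|\nabla\psi|^2+\psi^n)$.

\begin{lem}\label{lem:wick}
There is a function $\Xi(Z)\geq1$ of $Z|_{\La_6}$, each of whose moments under $\nu_\eps$ is bounded uniformly in $\eps$, with the following property. Let $r\in[5,6]\cap\eps\bZ$, let $B\subset\La_6$ be a cell and let $|g|,|\nabla g|\leq K$ on $B$. Assume that $B\subset\La_r$ or that $g=0$ outside $\La_{r-\eps}$. Then for $0\leq j\leq n$ and $0\leq l\leq n-1$,
\begin{align}
\Big|\int_Bg\,\wick{Z^j}\,\psi^l\Big|&\leq CK\,\Xi(Z)\,\cE_r(\psi)^\beta,\label{eq:wick1}\\
\Big|\int_Bg\,\wick{(Z+\psi)^j}\Big|&\leq CK\big(\Xi(Z)^{2n}+\cE_r(\psi)\big).\label{eq:wick2}
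\end{align}
\end{lem}
\begin{proof}
Let $\kappa:=n^{-2}$. For $X$ on $B$ and $0\leq k\leq N$, let $X_k$ be obtained by averaging $X$ over the dyadic squares of side $2^{-k}$. Set
\[
[X]_B:=\max_k2^{-\kappa k}\|X_k\|_\infty,\qquad\Xi(Z):=\sum_{B\subset\La_6}\sum_{j=0}^n[\wick{Z^j}]_B .
\]
By the bound on $G_\eps$, the average of $\wick{Z^j}$ over such a square has second moment at most $C(1+k)^n$. Hypercontractivity gives $\nu_\eps(\Xi^p)\leq C_p\sum_k4^k2^{-\kappa kp}(1+k)^{np/2}$, which is finite for $p>2/\kappa$.

We have $\int_BXf=\int_BX_0f_0+\sum_{k\geq1}\int_BX_k(f_k-f_{k-1})$. By the Poincar\'e inequality, $\|f_k-f_{k-1}\|_1\leq C\min(\|f\|_1,2^{-k}\|\nabla f\|_1)$. Summing over $k$,
\[
\Big|\int_BXf\Big|\leq C\,[X]_B\,\|f\|_1^{1-\kappa}\big(\|f\|_1+\|\nabla f\|_1\big)^\kappa .
\]
Take $f=g\psi^l$. H\"older's inequality gives $\|f\|_1\leq CK\cE_r^{l/n}$. The Sobolev inequality $\|\psi\|_{L_p(\La_r)}\leq C_p\cE_r^{1/2}$, $p<\infty$, gives $\|\nabla f\|_1\leq CK\cE_r^{l/2}$. Since $l/n+\kappa l/2\leq\beta$, we obtain~\eqref{eq:wick1}. For~\eqref{eq:wick2} expand $\wick{(Z+\psi)^j}=\sum_l\binom jl\wick{Z^{j-l}}\psi^l$, bound the term $\psi^n$ directly, and apply~\eqref{eq:wick1} and Young's inequality to the others.
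\end{proof}

\section{Stochastic quantization}\label{sec:sq}

\subsection{A priori bound}
\begin{prop}\label{prop:apriori}
Let $\gamma$ be a state in $\La_6$ for an admissible potential. On $\La_6\cup\partial\La_6$ there is a coupling of $\phi\sim\gamma$ with a field $Z$ such that $\operatorname{Law}(Z)\leq2\nu_\eps$ and $\bE\,\cE_5(\phi-Z)\leq C$. Consequently, for every cell $B\subset\La_5$, potential $Q'$ and bounded $f$,
\begin{equation}\label{eq:moments}
\gamma\Big(\Big|\int_B\wick{Q'(\cdot,\phi)}\Big|\Big)\leq C\|Q'\|_B,\qquad\gamma\Big(\Big|\int_Bf\phi\Big|^2\Big)\leq C\|f\|_\infty^2 .
\end{equation}
\end{prop}
\begin{proof}
Let $\Phi_0\sim\gamma$, and let $Z_0$ have the law $\nu_\eps$ conditioned on $\max_{\La_7}|Z_0|\leq M$. This law is a state in $\La_6$ for the zero potential, and it is at most $2\nu_\eps$ by~\eqref{eq:max}. Keep both fields fixed on $\partial\La_6$. In $\La_6$ solve
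\begin{align*}
\rd\Phi_t&=-\big((1-\Delta)\Phi_t+\wick{\partial_\tau Q(\cdot,\Phi_t)}\big)\rd t+\sqrt2\,\eps^{-1}\rd W_t-\rd\ell_t,\\
\rd Z_t&=-(1-\Delta)Z_t\,\rd t+\sqrt2\,\eps^{-1}\rd W_t-\rd\ell'_t,
\end{align*}
with the same Brownian motions and with normal reflection at the boundary of the cube $[-M,M]^{\La_6}$. Thus $\ell(x)$ increases only when $\Phi(x)=M$ and decreases only when $\Phi(x)=-M$, and likewise for $\ell'$. These finite dimensional equations are well posed~\cite{Ta}. They are reflected gradient diffusions, so they preserve the laws of $\Phi_0$ and $Z_0$.

The difference $\psi=\Phi-Z$ has bounded variation, and $\psi\,(\rd\ell-\rd\ell')\geq0$ at every site. Hence for $\zeta\geq0$ supported in $\La_6$,
\[
\frac12\int\zeta\,(\psi_T^2-\psi_0^2)\leq-\int_0^T\!\!\int\zeta\,\psi_t\big((1-\Delta)\psi_t+\wick{\partial_\tau Q(\cdot,\Phi_t)}\big)\rd t .
\]
The state space is compact. Averaging the law of $(\Phi_t,Z_t)$ over $t\in[0,T]$ and taking a limit point as $T\to\infty$, we obtain a coupling such that, for all such $\zeta$,
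\begin{equation}\label{eq:stationary}
\bE\int\zeta\,\psi\big((1-\Delta)\psi+\wick{\partial_\tau Q(\cdot,Z+\psi)}\big)\leq0 .
\end{equation}

Let $r_i:=6-2^{-i}$ and $e_i:=\bE\,\cE_{r_i}(\psi)$. For $0\leq i\leq N-4$ choose a smooth $\zeta\geq0$ which equals $1$ on $\La_{r_i}$, vanishes outside $\La_{(r_i+r_{i+1})/2}$ and has $C^2$ norm at most $C4^i$. Summation by parts gives
\[
\int\zeta\,\psi\,(-\Delta\psi)=\sum_{xy}\frac{\zeta_x+\zeta_y}2(\psi_x-\psi_y)^2-\frac12\int(\Delta\zeta)\,\psi^2,
\]
and the last term is bounded by $C4^i\cE_{r_{i+1}}^{2/n}$. Note that $2/n\leq\beta$. Next, $\psi\,\wick{\partial_\tau Q(\cdot,Z+\psi)}$ is the sum of $nb_n\psi^n\geq\lambda\psi^n/2$ and of multiples of $b_j\wick{Z^{j-l}}\psi^l$ with $l\leq n-1$. By~\eqref{eq:stationary}, \eqref{eq:wick1} and H\"older's inequality,
\[
e_i\leq C4^i\,\bE\big[\Xi(Z)\,\cE_{r_{i+1}}(\psi)^\beta\big]\leq C4^i\,e_{i+1}^\beta .
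\]
Since $|\psi|\leq2M$, we also have $e_{N-3}\leq C2^{nN}$. Iterating,
\[
\log e_0\leq\sum_{i\geq0}\beta^i\log(C4^i)+\beta^{N-3}\log(C2^{nN})\leq C .
\]
The first bound in~\eqref{eq:moments} follows from~\eqref{eq:wick2}. The second follows from $\phi=Z+\psi$.
\end{proof}

\begin{cor}\label{cor:perturb}
Let $L\in\bN_+$ and let $\gamma$ be a state in $\La_{L+6}$ for $Q$, where $\|Q-P_h\|_{\La_{L+6}}\leq\delta\leq\lambda/2n$. There is a state $\bar\gamma$ in $\La_L$ for $P_h$ with $\|\gamma-\bar\gamma\|_{\La_L}\leq CL^2\delta$.
\end{cor}
\begin{proof}
It suffices to consider a fixed boundary condition $\eta$. The potentials $Q_t:=Q+t1_{\La_L}(P_h-Q)$, $t\in[0,1]$, are admissible. The derivative of $\gamma^\eta_{\La_{L+6},Q_t}(E)$ in $t$ is the covariance of $1_E$ with $\int_{\La_L}\wick{(Q-P_h)(\cdot,\phi)}$. By~\eqref{eq:moments}, applied around each cell, it is bounded by $CL^2\delta$.
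\end{proof}

\subsection{Comparison with the free field}
Let $\varphi$ be the Gaussian field in $\La_4$ with covariance $(1-\Delta)^{-1}$ and zero boundary condition. For $v$ vanishing outside $\La_4$, the Cameron--Martin formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:CM}
\Pr(\varphi\in E)^2\leq\exp\big(\|v\|_{H^1}^2\big)\Pr(\varphi+v\in E),\qquad\|v\|_{H^1}^2:=\int(|\nabla v|^2+v^2).
\end{equation}
Fix a smooth $\theta$ which equals $1$ on $\La_2$ and vanishes outside $\La_{5/2}$.

\begin{prop}\label{prop:compare}
For every $\alpha>0$ there is $c(\alpha)>0$ such that the following holds for $\eps$ small, depending also on $\alpha$. If $\gamma$ is a state in $\La_6$ for an admissible potential, and $E$ is an event depending on the field in $\La_2$ with $\Pr(\varphi\in E)\geq\alpha$, then $\gamma(E)\geq c(\alpha)$.
\end{prop}
\begin{proof}
Let $\sH f$ be the function which equals $f$ outside $\La_4$ and solves $(1-\Delta)\sH f=0$ in $\La_4$. Put $u:=\sH\phi$ and $V(f):=\int_{\La_4}\wick{Q(\cdot,f)}$. Given $u$, the law of $\phi$ is that of $\varphi+u$ reweighted by $\cZ_u^{-1}e^{-V}1\{\max_{\La_4}|\cdot|\leq M\}$. By Jensen's inequality,
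\begin{equation}\label{eq:jensen}
\cZ_u^{-1}\geq\gamma(e^V\,|\,u)\geq\exp\big(-\gamma(|V|\,|\,u)\big).
\end{equation}
Take $\phi=Z+\psi$ from Prop.~\ref{prop:apriori}, independent of $\varphi$. We claim that, uniformly in $\gamma$ and $\eps$, the variables
\[
\gamma(|V|\,|\,u),\qquad\|\theta u\|_{H^1},\qquad V(\varphi+u)
\]
are tight, and that $\Pr(\max_{\La_4}|\varphi+u|>M)\to0$ as $\eps\to0$, uniformly in $\gamma$.

The first variable has bounded mean by~\eqref{eq:moments}. Since $\sH$ minimizes the $H^1$ norm, the Sobolev inequality gives $\cE_5(\sH\psi)\leq C\cE_5(\psi)^{n/2}$, so $\cE_5(\sH\psi)$ is tight. Testing the equation for $u$ with $\theta^2u$ yields
\[
\|\theta u\|_{H^1}^2=\sum_{xy}(\theta_x-\theta_y)^2u_xu_y\leq C\int_{\La_3}\big((\sH Z)^2+(\sH\psi)^2\big).
\]
For $x\in\La_3$ we have $\nu_\eps((\sH Z)_x^2)=\nu_\eps(Z_x(\sH Z)_x)\leq\max_{y\notin\La_4}G_\eps(x-y)\leq C$. This settles the second variable. Finally $\varphi+u=Z'+\sH\psi$, where $Z':=\varphi+\sH Z$ has law at most $2\nu_\eps$ by the Markov property. The remaining claims follow from~\eqref{eq:wick2}, \eqref{eq:max} and $\max_{\La_4}|\sH\psi|\leq\eps^{-1/2}\cE_5(\sH\psi)^{1/n}$.

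Choose $K$ such that the first two variables are both at most $K$ with probability at least $3/4$. Put $a:=\alpha^2e^{-K^2}/2$. Choose $K'$ such that, for small $\eps$ and with probability at least $3/4$,
\[
\Pr\big(V(\varphi+u)>K'\ \text{or}\ \max\nolimits_{\La_4}|\varphi+u|>M\ \big|\ u\big)\leq a .
\]
For $u$ in both events, \eqref{eq:CM} with $v=\theta u$ gives $\Pr(\varphi+u\in E\,|\,u)\geq2a$. By~\eqref{eq:jensen} we get $\gamma(E\,|\,u)\geq ae^{-K-K'}$. Such $u$ have probability at least $1/2$, which proves the claim.
\end{proof}

\section{Disagreement percolation}\label{sec:perc}

\begin{dfn}
A \emph{pair measure} $\bP$ on $D$ is the joint law of independent fields $\phi^\pm\sim\gamma^{\eta^\pm}_{D,Q^\pm}$, with admissible $Q^\pm$, and of independent uniform variables $U_x,U_{xy}\in[0,1]$ attached to the sites of $D$ and the edges meeting $D$. Put $q:=\phi^+-\phi^-$. An edge $xy$ is
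\[
\text{\emph{positive} if } q_x,q_y>0,\ U_{xy}>e^{-q_xq_y};\qquad\text{\emph{negative} if } q_x,q_y<0,\ U_{xy}<1-e^{-q_xq_y};
\]
and \emph{open} in either case. Given numbers $s_x\geq0$, which are zero unless specified, a site $x$ is \emph{marked} if $q_x>0$ and $U_x>e^{-2s_xq_x}$. Let $\cC$ consist of the marked sites and of the sites of $D$ joined by a path of positive edges to $\partial D$ or to a marked site.
\end{dfn}

We order configurations by $(\phi^+,-\phi^-,U)$. A pair measure satisfies the FKG inequality for this order, being a product of measures that do. The set $\cC$ is increasing and the set of negative edges is decreasing. By conditioning \emph{outside} $D'\subset D$ we mean fixing the variables at the sites not in $D'$ and at the edges not meeting $D'$. The result is a pair measure on $D'$.

\subsection{Cluster swapping}
\begin{lem}\label{lem:swap}
Let $q$ be a random field on $D$, independent of $U$, with fixed values $q\geq0$ on $\partial D$ and with density
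\[
F(q)\exp\Big(\frac12\sum_{xy}q_xq_y+\sum_xs_xq_x\Big),
\]
where $F$ is even in each coordinate. Condition on $|q|$, the open edges and the marked sites. Then $\cC$ is determined, $q>0$ on $\cC$, and the signs of $q$ on the remaining open clusters are independent and symmetric.
\end{lem}
\begin{proof}
In the joint density an open edge contributes $2\sinh(|q_xq_y|/2)1\{q_xq_y>0\}$, and a closed edge contributes $e^{-|q_xq_y|/2}$. A marked site contributes $2\sinh(s_x|q_x|)1\{q_x>0\}$, and an unmarked site contributes $e^{-s_x|q_x|}$. The signs enter only through the indicators.
\end{proof}

Let $t:=\phi^++\phi^-$. Since $\phi^+_x\phi^+_y+\phi^-_x\phi^-_y=(t_xt_y+q_xq_y)/2$, the lemma applies to a pair measure conditioned on $t$ whenever $\eta^+\geq\eta^-$ and $Q^\pm(x,\tau)=Q(x,\tau)\mp\eps^{-2}s_x\tau$. Reversing the sign of $q$ at fixed $t$ exchanges $\phi^+$ and $\phi^-$.

Let $\gamma^\pm_{L,h}$ be the measures in $\La_L$ with potential $P_h$ and boundary conditions $\pm M$. Let $\bP_{L,h}$ be their pair measure, and set
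\[
p_{\eps,h}(r,L):=\bP_{L,h}(\cC\cap\La_r\neq\emptyset),\qquad r\leq L.
\]
For $x\in\La_L$ and any two states $\gamma,\gamma'$ in $\La_L$ for $P_h$ we have
\begin{equation}\label{eq:swap}
\bE_{L,h}\big[q_x1\{x\in\cC\}\big]=\bE_{L,h}\,q_x,\qquad\|\gamma-\gamma'\|_{\La_r}\leq2p_{\eps,h}(r,L).
\end{equation}
The identity is immediate from the lemma. For the inequality, take the boundary conditions $(M,\eta)$ with any $\eta$. On the event $\cC\cap\La_r=\emptyset$ the two fields have the same distribution in $\La_r$. By monotonicity the complementary event has probability at most $p_{\eps,h}(r,L)$. Hence every state is within $p_{\eps,h}(r,L)$ of $\gamma^+_{L,h}$.

\subsection{Finite energy}
A \emph{circuit around} $z\in\bZ^2$ is a simple closed lattice path in $\La_2(z)\setminus\La_1(z)$ which surrounds $\La_1(z)$. Let $O_z$ be the event that some such circuit consists of negative edges. Let $Y_z$ be the integral of $q$ over those sites of $B(z)$ which are joined by a positive path to a positive circuit around $z$. Both depend only on the variables in $\La_2(z)$. The event $O_z$ is decreasing, and $Y_z\geq0$ is increasing.

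\begin{lem}\label{lem:circuit}
There is $c_0\in(0,1)$ such that $\bP(O_z)\geq c_0$ and $\bE Y_z\geq c_0$ for every pair measure on a set containing $\La_6(z)$.
\end{lem}
\begin{proof}
Take $z=0$. In Steps 1 and 2 we replace $\phi^\pm$ by independent copies of $\varphi$, so that $q$ has the law of $\sqrt2\varphi$.

\emph{Step 1: circuits.} We use Lupu's coupling~\cite{Lu}, see also~\cite[Sec.~2]{LW}. Open each edge with $\varphi_x\varphi_y>0$ with probability $1-e^{-2\varphi_x\varphi_y}$. Consider also the Poisson ensemble of lattice loops in $\La_4$ in which a rooted loop of length $k$ has intensity $\frac1{2k}(4+\eps^2)^{-k}$. The two can be coupled so that every edge traversed by a loop is open.

Consider the loops of even length $k\in[\eps^{-2},2\eps^{-2}]$ rooted within distance $1/4$ of $(3/2,0)$. There are at least $c\eps^{-2}$ roots, and the simple random walk returns at time $k$ with probability at least $c\eps^2$. By the invariance principle for bridges, the bridge stays in $\La_2\setminus\La_1$ and winds around $\La_1$ with probability at least $c$. Since $(1+\eps^2/4)^{-k}\geq e^{-1/2}$, these winding loops have total intensity at least $c$. Each contains a circuit around $0$. By Lemma~\ref{lem:swap} the signs of open clusters are symmetric. So a negative circuit exists with probability at least $c$, and so does a positive one.

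\emph{Step 2: mass.} If a positive circuit exists, let $\Gamma$ be the outermost one and let $I$ be the set of sites it encloses. The event that $\Gamma$ is a given circuit is determined outside the corresponding $I$. Conditionally on $\Gamma$ and on the variables outside $I$, we thus have $q=q^0+v$ on $I$. Here $q^0$ is $\sqrt2$ times the free field in $I$ with zero boundary condition, and $v\geq0$.

Let $v'$ solve $(1-\Delta)v'=0$ in $I$ with $v'=1$ on $\Gamma$. The function $e^{x_1-2}$ is a subsolution, so $e^{-2}\leq v'\leq1$ on $B(0)$. Put $q':=q^0+v'$, let $\cC'$ be its cluster of $\partial I$, and put $Y':=\int_{\cC'\cap B(0)}q'$. By Lemma~\ref{lem:swap}, $Y'$ is a conditional expectation of $\int_{B(0)}q'$. Its mean is therefore at least $e^{-2}$, and its second moment is at most $3$. By the Paley--Zygmund inequality, $Y'\geq c$ with probability at least $c$.

As $q+\theta\geq q'$ on $I\cup\Gamma$, the variable $Y_0$ computed from $q+\theta$ is at least $Y'$. Removing the shift by~\eqref{eq:CM}, we obtain $\Pr(Y_0\geq c)\geq c$.

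\emph{Step 3: interaction.} Let $F(\phi^+,\phi^-)$ be the probability over $U$ of $O_0$, or of $\{Y_0\geq c\}$. Its Gaussian mean is at least a universal constant $4\alpha$. Hence there is a set of $\phi^+$ of Gaussian measure at least $\alpha$, for each element of which $\{\phi^-:F\geq\alpha\}$ has Gaussian measure at least $\alpha$. Applying Prop.~\ref{prop:compare} to each field gives $\bE F\geq\alpha\,c(\alpha)^2$.
\end{proof}

\begin{lem}\label{lem:mass}
For a pair measure on a set containing $\La_6(z)$, and any $(s_x)$ vanishing on $\La_2(z)$,
\[
\bP(\cC\cap B(z)\neq\emptyset)\leq\min\Big(1-c_0,\ c_0^{-1}\,\bE\int_{\cC\cap B(z)}q\Big).
\]
\end{lem}
\begin{proof}
If $\cC$ meets $B(z)$, then it meets every circuit around $z$. So $O_z$ fails and $\int_{\cC\cap B(z)}q\geq Y_z$. By the FKG inequality, $\bE[Y_z1\{\cC\cap B(z)\neq\emptyset\}]\geq c_0\,\bP(\cC\cap B(z)\neq\emptyset)$.
\end{proof}

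\section{Influence of boundary conditions}\label{sec:influence}
From now on $r,L$ are integers. Set $\fm^\pm_{\eps,L}(h):=\gamma^\pm_{L,h}(\phi_0)$. These functions are non-decreasing in $h$. By monotonicity in the boundary condition,
\begin{equation}\label{eq:sandwich}
\fm^-_{\eps,L}(h)\leq\gamma(\phi_x)\leq\fm^+_{\eps,L}(h)\quad\text{for every state $\gamma$ in $\La_L(x)$ for $P_h$.}
\end{equation}
For the same reason, enlarging the domain lowers the $+$ measure and raises the $-$ measure. In particular $\fm^+_{\eps,7}(h)\leq\gamma^+_{6,h}(\int_{B(0)}\phi)\leq C$ by~\eqref{eq:moments}, and similarly for $\fm^-$. Thus $|\fm^\pm_{\eps,L}(h)|\leq C$ for $L\geq7$.

\subsection{Surface tension}
\begin{prop}\label{prop:surface}
There is $C_1$ such that for $L\geq7$ and $-h_*\leq a<b\leq h_*$,
\begin{equation}\label{eq:surface}
\int_a^b\big(\fm^+_{\eps,3L}(h)-\fm^-_{\eps,3L}(h)\big)\,\rd h\leq\frac{C_1}L\big(\fm^+_{\eps,L}(b)-\fm^-_{\eps,L}(a)\big).
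\end{equation}
\end{prop}
\begin{proof}
For $h\in[a,b]$ let $\hat\gamma^\pm_h$ be the measures in $\La_{2L}$ with boundary conditions $\pm M$ and external field $h$ on $\La_L$. On $\La_{2L}\setminus\La_L$ the external field is $b$ for $\hat\gamma_h^+$ and $a$ for $\hat\gamma^-_h$. Let $\cZ^\pm(h)$ be their partition functions. For $x\in\La_L$ we have $\La_{2L}\subset\La_{3L}(x)$, so $\hat\gamma_h^+(\phi_x)\geq\fm^+_{\eps,3L}(h)$ and $\hat\gamma_h^-(\phi_x)\leq\fm^-_{\eps,3L}(h)$. Since $\partial_h\log\cZ^\pm(h)=\hat\gamma^\pm_h(\int_{\La_L}\phi)$, the left hand side of~\eqref{eq:surface} is at most $T/4L^2$, where
\[
T:=\log\frac{\cZ^+(b)\,\cZ^-(a)}{\cZ^+(a)\,\cZ^-(b)} .
\]
We have to show that $T\leq CLu$, where $u:=\fm^+_{\eps,L}(b)-\fm^-_{\eps,L}(a)$.

Let $\bP_0$ be the pair measure of $\hat\gamma^\pm_{(a+b)/2}$ and let $\sigma:=(b-a)/2$. Define $\cC$ using $s_x=\eps^2\sigma$ outside $\La_L$ and $s_x=0$ on $\La_L$. Then Lemma~\ref{lem:swap} applies to $\bP_0$. Put $X:=\int_{\La_L\cap\cC}q$ and $X':=\int_{\La_L\setminus\cC}q$. Under $\bP_0$ the pairs $(X,X')$ and $(X,-X')$ have the same law. The pair measure $\bP$ of $\gamma^+_{2L,b}$ and $\gamma^-_{2L,a}$ is proportional to $e^{\sigma(X+X')}\bP_0$. Therefore
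\[
e^{-T}=\frac{\bE_0\,e^{-\sigma(X+X')}}{\bE_0\,e^{\sigma(X+X')}}=\frac{\bE_0\,e^{-\sigma X+\sigma X'}}{\bE_0\,e^{\sigma(X+X')}}=\bE\,e^{-2\sigma X}.
\]
Under $\bP$ the signs of the clusters outside $\cC$ have non-negative conditional mean. Together with~\eqref{eq:sandwich} this gives
\[
\bE\big[q_x1\{x\in\cC\}\big]\leq\bE\,q_x\leq u,\qquad x\in\La_L .
\]
By Lemma~\ref{lem:mass}, a given cell in $\La_{L-2}$ is missed by $\cC$ with probability at least $\max(c_0,1-u/c_0)\geq e^{-Cu}$.

Let $E$ be the event that $\cC$ misses all cells of $\La_{L-2}\setminus\La_{L-3}$. There are at most $8L$ of them. On $E$ the set $\cC$ misses $\La_{L-2}$, so $X$ equals the integral $X_1$ of $q$ over $\cC\cap(\La_L\setminus\La_{L-2})$. The variable $X_1$ is increasing and $\bE X_1\leq16Lu$. The FKG and Jensen inequalities give
\[
\bE\,e^{-2\sigma X}\geq\bP(E)\,\bE\,e^{-2\sigma X_1}\geq e^{-CLu}.\qedhere
\]
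\end{proof}

\subsection{Finite size criterion}
\begin{prop}\label{prop:layers}
For all $L\geq16$, $k\in\bN_+$ and $|h|\leq h_*$,
\[
p_{\eps,h}(L,3L)\leq\frac{(Ck)^k}L+\frac{CL}k\big(\fm^+_{\eps,L}(h)-\fm^-_{\eps,L}(h)\big).
\]
\end{prop}
\begin{proof}
Let $\bP=\bP_{3L,h}$. For $r\in J:=\{L,\dots,2L-8\}$, let $A_r$ be the event that $\cC$ meets the layer $\La_{r+1}\setminus\La_r$. Let $n_r$ be the number of cells of the thick layer $\La_{r+8}\setminus\La_{r-7}$ met by $\cC$. By Lemma~\ref{lem:mass}, \eqref{eq:swap} and~\eqref{eq:sandwich},
\[
\bE\,n_r\leq CL\big(\fm^+_{\eps,L}(h)-\fm^-_{\eps,L}(h)\big).
\]
If $\cC$ meets $\La_L$, then $A_r$ occurs. Hence $p_{\eps,h}(L,3L)\leq\bP(A_r,\,n_r\leq k)+\bE\,n_r/k$. Averaging over $r\in J$, we see that it suffices to prove
\begin{equation}\label{eq:sigma}
\Sigma_k:=\sum_{r\in J}\bP(A_r,\ n_r\leq k)\leq(Ck)^k .
\end{equation}

Fix $r$ and a cell $B(z)\subset\La_{r+1}\setminus\La_r$. Let $E_z$ be the event that a positive path avoiding $\La_6(z)$ joins $\partial\La_{3L}$ to $\partial\La_6(z)$. It is determined outside $\La_6(z)$. Let $F_z$ be the decreasing event that $\cC$ meets at most $k-1$ cells of the thick layer other than $B(z)$. Condition outside $\La_6(z)$, and apply the FKG inequality and Lemma~\ref{lem:circuit}:
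\begin{align*}
\bP(\cC\cap B(z)\neq\emptyset,\ n_r\leq k)&\leq\bP(E_z\cap F_z)\leq c_0^{-1}\bP(E_z\cap F_z\cap O_z)\\
&\leq c_0^{-1}\bP(E_z,\ n_r\leq k-1).
\end{align*}
The last step holds because $\cC$ misses $B(z)$ on $O_z$. On $E_z$ the set $\cC$ meets a cell $B(z')$ with $|z-z'|_\infty\leq7$, and this cell lies in the thick layer. Thus $\sum_z1_{E_z}\leq15^2n_r$. Summing over $z$,
\[
\bP(A_r,\ n_r\leq k)\leq Ck\,\bP(1\leq n_r\leq k-1)\leq Ck\big(\bP(A_r,\ n_r\leq k-1)+\bP(A_r^c,\ n_r\geq1)\big).
\]
Every site of $\cC$ is connected to $\partial\La_{3L}$. So on $A_r^c\cap\{n_r\geq1\}$ the innermost layer met by $\cC$ has index in $\{r+1,\dots,r+7\}$. In each configuration this happens for at most $7$ values of $r$. Hence $\Sigma_k\leq Ck(\Sigma_{k-1}+7)$. As $\Sigma_0=0$, the bound~\eqref{eq:sigma} follows.
\end{proof}

\begin{lem}\label{lem:peierls}
If $p_{\eps,h}(L,3L)\leq8^{-16}$, then $p_{\eps,h}(r,r+s)\leq Cr\,2^{-s/2L}$ for all $r,s\in\bN_+$.
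\end{lem}
\begin{proof}
Tile the plane by $\La_L(z)$, $z\in2L\bZ^2$. Call a tile bad if a positive path joins it to $\partial\La_{3L}(z)$. If $\La_{3L}(z)\subset\La_{r+s}$, then by monotonicity this has probability at most $8^{-16}$, conditionally outside $\La_{3L}(z)$.

Let $j:=\lfloor s/2L\rfloor-1$, which we may assume positive. A positive path from $\La_r$ to $\partial\La_{r+s}$ yields, after loop erasure, a self-avoiding chain of $j$ adjacent bad tiles starting at the boundary of $\La_r$. All the corresponding boxes $\La_{3L}(z)$ lie in $\La_{r+s}$. There are at most $Cr4^j$ such chains. In each of them at least $j/16$ centres are congruent modulo $8L$, and their boxes are at distance at least $2L$ from each other. So a given chain is bad with probability at most $8^{-j}$.
\end{proof}

\subsection{Removal of the lattice}
By Helly's theorem we can fix a sequence $\eps\to0$ along which $\fm^\pm_{\eps,L}(h)$ converges, for all $L\geq7$ and $h\in\bR$, to some $\fm^\pm_L(h)$. From now on $\eps$ belongs to this sequence. Set
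\[
\fm^\pm(h):=\lim_{L\to\infty}\fm^\pm_L(h),\qquad p_h(r,L):=\limsup_{\eps\to0}p_{\eps,h}(r,L).
\]
We have $\fm_L^-\leq\fm^-\leq\fm^+\leq\fm_L^+$. By dominated convergence~\eqref{eq:surface} holds for $\fm^\pm_L$. Letting $L\to\infty$ shows that $\fm^+=\fm^-$ almost everywhere. Both functions are non-decreasing, so
\begin{equation}\label{eq:interlace}
\fm^+(h)\leq\fm^-(h')\quad\text{for }h<h'.
\end{equation}

\begin{thm}\label{thm:lattice}
Let $\fm$ be any function with $\fm^-\leq\fm\leq\fm^+$, and let $\chi$ be defined from it as in the introduction.
\begin{itemize}
\item[(A)] If $\fm$ is continuous at $h$, then $\lim_{L\to\infty}p_h(r,L)=0$ for every $r$.
\item[(B)] If $\chi(h)<\infty$, there are a neighbourhood $I$ of $h$ and $C,m\in(0,\infty)$ such that $p_{h'}(r,r+s)\leq Cre^{-ms}$ for all $h'\in I$ and $r,s\in\bN_+$. Moreover, $\fm$ is Lipschitz on $I$.
\end{itemize}
\end{thm}
\begin{proof}
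Take $h_*=|h|+1$. In this proof constants may depend on $h$.

(A) By~\eqref{eq:interlace}, continuity gives $\fm^+(h)=\fm^-(h)$. By Lemma~\ref{lem:mass}, \eqref{eq:swap} and~\eqref{eq:sandwich},
\[
p_h(r,L)\leq Cr^2\big(\fm^+_{L-r}(h)-\fm^-_{L-r}(h)\big)\longrightarrow0 .
\]

(B) For large $j$ put $L_j:=3^j$, $\delta_j:=9C_1/L_j$ and $u_j:=\fm^+_{L_j}(h+\delta_j)-\fm^-_{L_j}(h-\delta_j)$. Apply~\eqref{eq:surface} with $L=L_j$ and $[a,b]=[h-\delta_j,h+\delta_j]$. The integrand is non-negative, and it is at least
\begin{align*}
&\fm^+_{L_{j+1}}(h+\delta_{j+1})-\fm(h+\delta_j)&&\text{on }[h+\delta_{j+1},h+\delta_j],\\
&\fm(h-\delta_j)-\fm^-_{L_{j+1}}(h-\delta_{j+1})&&\text{on }[h-\delta_j,h-\delta_{j+1}].
\end{align*}
Both intervals have length $6C_1/L_j$. Since $\chi(h)<\infty$, we obtain
\[
u_{j+1}\leq\frac{u_j}6+\fm(h+\delta_j)-\fm(h-\delta_j)\leq\frac{u_j}6+\frac C{L_j}.
\]
Thus $L_{j+1}u_{j+1}\leq\frac12L_ju_j+3C$, and $L_ju_j\leq C_2$ for all large $j$.

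By monotonicity in the external field and Prop.~\ref{prop:layers}, for each large $j$ and all sufficiently small $\eps$,
\[
p_{\eps,h'}(L_j,3L_j)\leq\frac{(Ck)^k}{L_j}+\frac{2CC_2}k\qquad\text{for all }h'\in I:=(h-\delta_j,h+\delta_j).
\]
Choose first $k$ and then $j$ so that the right hand side is at most $8^{-16}$. Lemma~\ref{lem:peierls} gives the exponential bound, uniformly in $h'\in I$ and small $\eps$.

It remains to prove the Lipschitz property. Conditioning outside $\La_7$ in the first formula of~\eqref{eq:swap} and using monotonicity, we get for $h'\in I$ and $L\geq8$
\begin{equation}\label{eq:expm}
\fm^+_{\eps,L}(h')-\fm^-_{\eps,L}(h')\leq\big(\fm^+_{\eps,7}(h')-\fm^-_{\eps,7}(h')\big)\,p_{\eps,h'}(8,L)\leq Ce^{-mL}.
\end{equation}
Let $\gamma_{h'}$ be the measure in $\La_{L+6}$ with zero boundary condition and external field $h'1_{\La_L}$. Write $\Phi_z:=\int_{B(z)}\phi$. Then
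\[
\partial_{h'}\gamma_{h'}(\Phi_0)=\sum_{B(z)\subset\La_L}\Cov_{\gamma_{h'}}(\Phi_0,\Phi_z).
\]
All $\Phi_z$ in the sum have bounded second moments by~\eqref{eq:moments}. If $|z|_\infty\geq10$, condition outside $\La_{|z|_\infty-1}$. This fixes $\Phi_z$. By~\eqref{eq:sandwich} and~\eqref{eq:expm} it leaves the conditional mean of $\Phi_0$ in a deterministic interval of length $Ce^{-m|z|_\infty}$. So the sum is bounded uniformly in $L$, $\eps$ and $h'\in I$. Finally, $\gamma_{h'}(\Phi_0)$ lies between $\fm^\pm_{\eps,L-1}(h')$. Letting $\eps\to0$ and then $L\to\infty$, and using~\eqref{eq:expm}, we conclude that $\fm$ is Lipschitz on $I$.
\end{proof}

\section{Infinite volume measure}\label{sec:infinite}

\subsection{Gibbs measures in a box}
We use the lattice approximation theorem of Guerra, Rosen and Simon~\cite[Sec.~IV.1]{GRS}, \cite[Sec.~VIII.1]{Si}. The fields $\phi_\eps\sim\nu_\eps$ and $\phi\sim\nu$ can be coupled so that, for every $g\in C_c^\infty(\bR^2)$ and every polynomial $W$, the lattice sum $\int g\,\wick{W(\phi_\eps)}$ converges to $\int g\,\wick{W(\phi)}\,\rd x$ in all $L_p$, $p<\infty$. If $g\geq0$ and $W$ is bounded below, the same holds for $\exp(-\int g\,\wick{W(\phi_\eps)})$.

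Fix $f_0\in C_c^\infty(\operatorname{int}B(0))$ with $f_0\geq0$ and $\int f_0=1$.

\begin{prop}\label{prop:transfer}
Let $L\geq\max(r,8)$ and $\delta\leq\lambda/2n$. Let $\mu,\mu'$ be Gibbs in $\La_{L+7}$ for smooth potentials $Q,Q'$ which are within $\delta$ of $P_h$ in the norm $\|\cdot\|_{\La_{L+8}}$. Then
\begin{itemize}
\item[(A)] $\|\mu-\mu'\|_{\La_r}\leq2p_h(r,L)+CL^2\delta$,
\item[(B)] $\mu(\phi(f_0)^2)\leq C$ and $\fm^-_{L-1}(h)-CL\sqrt\delta\leq\mu(\phi(f_0))\leq\fm^+_{L-1}(h)+CL\sqrt\delta$.
\end{itemize}
\end{prop}
\begin{proof}
Let $D:=\operatorname{int}\La_{L+7}$. Choose a smooth $\zeta\geq0$ which equals $1$ on $D$ and is supported in $\La_{L+8}$, and put $V:=\int\zeta\,\wick{Q(x,\phi)}\,\rd x$. For large $K$,
\[
\zeta Q=\sum_{j=0}^{n-1}\sum_\pm\zeta\Big(\frac{b_n}{2n}\pm\frac{b_j}{2K}\Big)\big(\tau^n\pm K\tau^j\big)
\]
is a sum of terms $gW$ with $g\geq0$ and $W$ bounded below. By H\"older's inequality the lattice versions $e^{-V_\eps}$ converge to $e^{-V}$ in all $L_p$.

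The probability measure $\nu^V\propto e^{-V}\nu$ is equivalent to $\nu$, and by the Cameron--Martin formula it is Gibbs in $D$ for $Q$. Let $\varrho$ be the density of $\mu$ with respect to $\nu^V$ on $\cF_D$. Comparing Def.~\ref{def:gibbs} for the two measures gives $\varrho(\phi+f)=\varrho(\phi)$ a.e., for every $f\in C_c^\infty(D)$.

Choose $f_i\in C_c^\infty(D)$ forming an orthonormal basis of $H^1_0(D)$. Under $\nu$ the variables $\xi_i:=\phi((1-\Delta)f_i)$ are independent of each other and of the family $\phi(g)$, where $g\in H^{-1}(\bR^2)$ is supported outside $D$. Together they generate the whole $\sigma$-algebra, and a shift along $f_i$ moves only $\xi_i$. So $\varrho$ depends on none of the $\xi_i$, and by the zero--one law it is a function of the $\phi(g)$. Each such $g$ is an $H^{-1}$ limit of test functions vanishing on $\La_{L+6}$. Therefore $\varrho$ is an $L_1(\nu^V)$ limit of densities
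\[
\varrho'=G(\phi(g_1),\dots,\phi(g_k)),
\]
with $G$ positive, bounded and continuous, and with $g_i\in C_c^\infty(\bR^2)$ vanishing on $\La_{L+6}$.

For such $\varrho'$ consider the lattice probability measure
\[
\gamma_\eps\propto\varrho'\,e^{-V_\eps}\,1\{\max\nolimits_{\La_{L+7}}|\phi|\leq M\}\,\nu_\eps .
\]
It is a state in $\La_{L+6}$ for $Q$. By the lattice approximation and~\eqref{eq:max}, it converges to $\varrho'\nu^V$ on bounded continuous cylindrical functions. By Cor.~\ref{cor:perturb} it is within $CL^2\delta$ of a state $\bar\gamma_\eps$ in $\La_L$ for $P_h$. We treat $\mu'$ in the same way and apply~\eqref{eq:swap}. This proves (A), because continuous cylindrical functions with values in $[0,1]$ determine $\|\cdot\|_{\La_r}$.

By~\eqref{eq:moments}, $\phi(f_0)$ has a bounded second moment under $\gamma_\eps$ and $\bar\gamma_\eps$. By the Cauchy--Schwarz inequality its two means differ by at most $CL\sqrt\delta$. The mean under $\bar\gamma_\eps$ is controlled by~\eqref{eq:sandwich}. The second moment bound survives the limits $\eps\to0$ and $\varrho'\to\varrho$ and provides uniform integrability. This proves (B).
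\end{proof}

\subsection{The sphere in stereographic coordinates}
\begin{prop}\label{prop:sphere}
The measure $\tilde\mu_{R,h}$ is a Gibbs measure for a smooth potential $Q_R$ such that $\|Q_R-P_h\|_{\La_{L+8}}\leq CL^2/R^2$ for $1\leq L\leq R$.
\end{prop}
\begin{proof}
The Gaussian measure $\tilde\nu_R:=\jmath_R^*\sharp\nu_R$ has squared Cameron--Martin norm $\int(|\nabla f|^2+w_Rf^2)$. We first check that it is equivalent to $\nu$ on $\cF_\La$ for every box $\La$. In a larger box, each of the two fields is the sum of its Dirichlet field and an independent smooth function. On $\La$ that function agrees with a Cameron--Martin vector, so each field is equivalent on $\cF_\La$ to its Dirichlet field. The two Dirichlet fields are equivalent by the Feldman--H\'ajek theorem. Indeed, their Cameron--Martin norms are comparable, and $(1-\Delta)^{-1/2}(w_R-1)(1-\Delta)^{-1/2}$ is Hilbert--Schmidt on a bounded planar box.

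Next we compare the Wick orderings. Let $\vartheta$ be the angle between $\jmath_R(x)$ and $\jmath_R(y)$, so that $2R\sin(\vartheta/2)=(w_R(x)w_R(y))^{1/4}|x-y|$. In terms of the Legendre polynomials $\mathrm P_l$, the covariance of $\tilde\nu_R$ is
\[
\tilde G_R(x,y)=\frac1{4\pi}\sum_{l\geq0}\frac{2l+1}{R^2+l(l+1)}\,\mathrm P_l(\cos\vartheta).
\]
Subtract the classical series $\sum_{l\geq1}\frac{2l+1}{l(l+1)}\mathrm P_l(\cos\vartheta)=-1-2\log\sin(\vartheta/2)$ from the sum. The difference converges absolutely and uniformly. Hence $4\pi\tilde G_R+2\log\sin(\vartheta/2)$ is continuous, and its value on the diagonal is
\[
\lim_{K\to\infty}\Big(\sum_{l=0}^{K-1}\frac{2l+1}{R^2+l(l+1)}-2\log K\Big)-2\gamma_E=-2\log R-2\gamma_E+\kappa_R,\qquad|\kappa_R|\leq CR^{-2}.
\]
Here $\gamma_E$ is Euler's constant. We used the midpoint rule for $t\mapsto2t/(R^2-\frac14+t^2)$, whose second derivative has $L_1$ norm $O(R^{-2})$. The covariance $G$ of $\nu$ satisfies $4\pi G(x)=-2\log(|x|/2)-2\gamma_E+o(1)$ as $x\to0$. So $\tilde G_R(x,y)-G(x-y)$ is continuous, with diagonal values
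\[
d_R(x)=\frac{\kappa_R-\log w_R(x)}{4\pi}.
\]

Compute the Wick powers for both measures with the same mollifier. The variances of the mollified fields differ by $d_R(x)+o(1)$, locally uniformly. Hence, tested with compactly supported functions, $P_h$ Wick ordered for $\tilde\nu_R$ equals $P_h(\cdot,d_R(x))$ Wick ordered for $\nu$. The same holds for the derivatives of $P_h$. The Cameron--Martin formula for $\nu_R$ now yields Def.~\ref{def:gibbs} with
\[
Q_R(x,\tau)=w_R(x)\,P_h(\tau,d_R(x))+\tfrac12(w_R(x)-1)\,\tau^2 .
\]
On $\La_{L+8}$ the functions $w_R-1$, $d_R$ and their gradients are $O(L^2/R^2)$, which gives the bound.
\end{proof}

\subsection{Convergence and uniqueness}\label{sec:convergence}
Let $\fm$ be the magnetization from the introduction. Apply Prop.~\ref{prop:transfer}~(B) to $\tilde\mu_{R,h}$. Let $R\to\infty$ along the subsequence defining $\mu_h$, and then let $L\to\infty$. We obtain $\fm^-\leq\fm\leq\fm^+$, so Thm.~\ref{thm:lattice} applies.

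By~\eqref{eq:interlace} the function $\fm$ is non-decreasing. Hence $\cN_0$ is at most countable, and $\cN$ has measure zero by Lebesgue's differentiation theorem. The Lipschitz statement in Thm.~\ref{thm:lattice}~(B) shows that $\cN$ is closed. Any two choices of $\fm$ are monotone and agree almost everywhere, so they give the same $\cN_0$ and $\cN$.

Props.~\ref{prop:transfer} and~\ref{prop:sphere} give, for $R'\geq R$ and $L\geq\max(r,8)$,
\begin{equation}\label{eq:cauchy}
\|\tilde\mu_{R,h}-\tilde\mu_{R',h}\|_{\La_r}\leq2p_h(r,L)+CL^4R^{-2}.
\end{equation}
The propositions apply when $R/L$ is large. Otherwise~\eqref{eq:cauchy} holds trivially after increasing $C$.

Let $h\notin\cN_0$. By~\eqref{eq:cauchy} and Thm.~\ref{thm:lattice}~(A), the sequence is Cauchy in every $\|\cdot\|_{\La_r}$. Its limit agrees with each accumulation point on bounded continuous cylindrical functions. So there is only one accumulation point, and tightness gives weak convergence. If $h\notin\cN$, let $R'\to\infty$ in~\eqref{eq:cauchy} and take $L=r+8+\lceil2m^{-1}\log R\rceil$. By Thm.~\ref{thm:lattice}~(B) this proves~\eqref{eq:rate}.

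Again let $h\notin\cN_0$. For a box $\La$ let $\varrho_R$ be the density of $\tilde\mu_{R,h}$ with respect to $\nu$ on $\cF_\La$. These densities converge in $L_1(\nu)$ to the density of $\mu_h$. The Gibbs property is equivalent to
\[
\varrho_R(\phi+f)=\varrho_R(\phi)\exp\Big(-\int\wick{Q_R(x,\phi+f)-Q_R(x,\phi)}\,\rd x\Big)\qquad\nu\text{-a.e.}
\]
Both sides converge in $\nu$-probability, so $\mu_h$ is a Gibbs measure for $P_h$. It is the only one, by Prop.~\ref{prop:transfer}~(A) with $\delta=0$ and $L\to\infty$.

\section{Clustering and mass gap}\label{sec:clustering}
Let $h\notin\cN_0$ and $L\geq\max(r,8)$. Let $G\geq0$ be measurable with respect to a bounded region outside $\La_{L+7}$, with $\mu_h(G)=1$. Since $G(\phi-f)=G(\phi)$ for $f\in C_c^\infty(\operatorname{int}\La_{L+7})$, the measure $G\mu_h$ is Gibbs in $\La_{L+7}$ for $P_h$. Prop.~\ref{prop:transfer}~(A) gives $\|G\mu_h-\mu_h\|_{\La_r}\leq2p_h(r,L)$. By linearity and density,
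\begin{equation}\label{eq:phi-mixing}
|\Cov_{\mu_h}(F,G)|\leq C\,p_h(r,L)\,\|F\|_\infty\|G\|_{L_1(\mu_h)}
\end{equation}
for all $\cF_{\La_r}$-measurable $F$ and $\cF_{\bR^2\setminus\La_{L+7}}$-measurable $G$.

Let $T_a$ denote translation by $a\in\bR^2$. By~\eqref{eq:phi-mixing} and Thm.~\ref{thm:lattice}~(A), we have $\Cov_{\mu_h}(F,T_aG)\to0$ as $|a|\to\infty$ for bounded local $F,G$. Such functions are dense in $L_2(\mu_h)$ and $T_a$ is unitary, so the same holds for all $F,G\in L_2(\mu_h)$. By OS0 this includes $\phi^{\otimes k}(f)$ for $f\in\mathscr S(\bR^{2k})$, which is OS4.

Now let $h\notin\cN$. The bound~\eqref{eq:mixing} follows from~\eqref{eq:phi-mixing} and Thm.~\ref{thm:lattice}~(B), and it is trivial for bounded $s$. Let $H$ be the Hamiltonian and $\Omega$ the vacuum in the Osterwalder--Schrader Hilbert space, and let $\Theta$ be the time reflection. The vectors $[F]$, with $F$ bounded and measurable with respect to a bounded region at positive times, are dense. For each of them,
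\[
\langle[F],e^{-tH}[F]\rangle-|\langle\Omega,[F]\rangle|^2=\Cov_{\mu_h}\big(\overline{\Theta F},T_{(t,0)}F\big)\leq C_Fe^{-mt},\qquad t\geq0 .
\]
By the spectral theorem, the component of $[F]$ orthogonal to $\Omega$ has its spectral measure in $[m,\infty)$. Hence $H\geq m$ on $\Omega^\perp$. All claims of Thm.~\ref{thm:main} are now proved.

\begin{proof}[Proof of Corollary~\ref{cor:quartic}]
Constants are Cameron--Martin vectors for $\nu_R$. The substitution $\tau\mapsto\tau-a_3$ removes the cubic term of $\tau^2/2+P_h(\tau)$ and leaves the linear term $(h_0-h)\tau$. So we may assume that $P$ is even and $h_0=0$.

The GHS inequality of Ellis, Monroe and Newman~\cite{EMN} applies to ferromagnetic pair interactions with an even single site potential whose derivative is convex on $[0,\infty)$. It states that all second derivatives of the magnetization in the external fields are non-positive when these fields are non-negative. Our single site measure is the limit, as $k\to\infty$, of those given by an even quartic polynomial plus $(\tau/M)^{2k}$, which are of this type. The boundary condition $+M$ acts as a non-negative field. Hence $\fm^+_{\eps,L}$ is concave on $[0,\infty)$, and so is $\fm^+$. In particular $\fm^+$ is locally Lipschitz on $(0,\infty)$, where it equals $\fm$ by~\eqref{eq:interlace}. Thus $\chi(h)<\infty$ for $h>0$, and by symmetry for $h<0$.
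\end{proof}

\end{document}
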